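\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\RP}{{\sf RePair}}
\newcommand{\claim}[1]{\medskip\noindent{\em Claim #1.}\ }

\title{The approximation ratio of RePair is $2^{(\log n)^{1/2+o(1)}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The approximation ratio of \RP{} for the smallest grammar problem was known to lie between
$\Omega(\log n/\log\log n)$ and $O((n/\log n)^{2/3})$. We improve the lower bound to
$2^{\Omega(\sqrt{\log n})}$, using binary words, and the upper bound to
$2^{O(\sqrt{\log n\log\log n})}$, for all alphabets. Hence the ratio grows faster than every power
of $\log n$ and slower than every positive power of $n$. Both bounds hold however ties are broken.
\end{abstract}

\section{Introduction}

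A grammar-based compressor describes a word $w$ by a context-free grammar that generates $w$ and
nothing else, a so-called \emph{straight-line program} (SLP). A widely used example is
\RP~\cite{LM}, which keeps replacing a most frequent pair of adjacent symbols by a new nonterminal.
The approximation ratio of a compressor is the worst-case quotient, over words of length $n$, of the
size of its output and the size of a smallest SLP.

Charikar et al.~\cite{CL} proved that the ratio of \RP{} is in $\Omega(\sqrt{\log n})$ and in
$O((n/\log n)^{2/3})$. Hucke, Je\.{z} and Lohrey~\cite{HJL} raised the lower bound to
$\Omega(\log n/\log\log n)$, see also~\cite{BH}. To our knowledge neither bound has been improved
since. We show that for large $n$ the ratio lies between
\[ 2^{c\sqrt{\log n}} \qquad\text{and}\qquad 2^{C\sqrt{\log n\log\log n}} \]
for constants $c,C>0$. This determines the logarithm of the ratio up to a factor
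$O(\sqrt{\log\log n})$. We do not close this remaining gap.

Both bounds come from one phenomenon. Two occurrences of the same word can be parsed differently,
because a difference in their contexts travels through them. Each step of this journey lowers the
frequency at which \RP{} works. Roughly speaking, carrying one bit across $\Lambda$ symbols costs a
factor $\Lambda$ in frequency, so about $\log n/\log\Lambda$ bits can be carried that far.
Balancing $\Lambda$ against $2^{\log n/\log\Lambda}$ explains the square root.

\paragraph{Related work.}
A ratio of $O(\log n)$ is achievable in polynomial time~\cite{CL,Je,Ry}. \RP{} has a constant ratio
on unary words~\cite{HR} and is optimal on Fibonacci words~\cite{MIH}. Its performance with a
bounded number of rounds, known as byte-pair encoding, is studied in~\cite{KV}. Recently
Hucke~\cite{Hu} proved the lower bound $\Omega(\log n/\log\log n)$ for the compressor {\sf Greedy}.

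We use several earlier ideas. Parsing one word at many offsets underlies the lower bounds for
{\sf BISECTION}~\cite{CL,BH}. As in~\cite{HJL}, we bound the output from below by counting the
factors of an intermediate word. Auxiliary words that force a sequence of rounds appear
in~\cite{Hu}. That one round lets the context affect only the first and the last run of a factor is
familiar from recompression~\cite{Je,SO}. Lemmas~\ref{variants} and~\ref{patterns} are close to
results of Furuya et al.~\cite{FT} on most frequent maximal repeats.

\section{Preliminaries}

Logarithms are to base two. A \emph{factor} of a word is a contiguous subword, a \emph{digram} is a
word of length two, and a \emph{run} is a factor of the form $x^j$ for a symbol $x$. The
\emph{count} of $u$ in $w$ is the largest number of pairwise non-overlapping occurrences of $u$
in~$w$.

An SLP is an acyclic context-free grammar with exactly one rule for each nonterminal and nonempty
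right-hand sides. Each symbol derives a unique word, its \emph{value}. The \emph{size} of an SLP is
the total length of its right-hand sides, and $g(w)$ is the least size of an SLP for $w$. We need
two known results.

\begin{lemma}[{\cite[Lemma~3]{CL}}]\label{mk}
A word $w$ has at most $k\cdot g(w)$ different factors of length $k$.
\end{lemma}

\begin{lemma}[\cite{Ry}]\label{balanced}
A word $w$ of length $n\ge2$ has an SLP in Chomsky normal form with $O(g(w)\log n)$ rules whose
derivation tree has depth $O(\log n)$.
\end{lemma}

For a compressor $\mathcal C$, let $\alpha_{\mathcal C}(k,n)$ be the maximum of
$|\mathcal C(w)|/g(w)$ over all words of length $n$ over $k$ letters, and let
$\alpha_{\mathcal C}(n)=\alpha_{\mathcal C}(n,n)$.

\section{RePair}

An \emph{execution} of \RP{} on a word $w$ of length $n$ is a sequence $w=w_0,w_1,\dots,w_T$.
Round $r$ picks any digram of maximal count $f_r\ge2$ in $w_{r-1}$ and replaces it, from left to
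right, by a new nonterminal. No digram has count two in $w_T$. The \emph{size} of the execution is
that of the resulting SLP, namely $2T+|w_T|$.

Number the positions before, between and after the letters of $w$ by $0,\dots,n$. A \emph{cut} at
time $r$ is a position where a symbol of $w_r$ begins or ends. Rounds only remove cuts. An inner cut
carries the digram formed by the two symbols that meet there, and it is \emph{sharp} if these
symbols differ. The following facts are immediate.
\begin{itemize}
\item[(F1)] If two cuts survive a sequence of replacements, then the word between them changes
exactly as it would on its own.
\item[(F2)] The digram at a cut determines the digrams at this cut at all earlier times, and the
count of the digram at a cut never increases. In particular $f_1\ge f_2\ge\cdots$.
\end{itemize}

The papers~\cite{CL,HJL} use a variant of \RP{} that replaces, from left to right, a most frequent
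\emph{maximal string}. This is a word of length at least two whose count in the right-hand sides is
at least two and is not reached by any longer word.

\begin{lemma}\label{variants}
If this variant produces an SLP of size $m$ for $w$, then some execution on $w$ has size between $m$
and $2m$.
\end{lemma}

\begin{proof}
Inductively, the start rule is a word of an execution, and every digram in another rule has total
count one, so only the start rule matters. Let $f$ be the largest count of a digram. A longest word
of count $f$ is maximal, so the chosen string $\gamma$ and all its digrams have count $f$. None of
these digrams remains in the start rule after the round, and none has count two in $\gamma$, since
otherwise its count would have exceeded $f$.

If $\gamma$ contains a digram $xy$ with $x\ne y$, then all occurrences of $xy$ lie in the replaced
occurrences of $\gamma$. We replace $xy$ and then attach the other symbols of $\gamma$ one at a
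time. Each of these digrams has count $f$, which is maximal by (F2). Otherwise $\gamma$ is $xx$ or
$xxx$. In the second case all maximal runs of $x$ have length one or three, and we replace $xx$ by
$X$ and then $Xx$. In all cases we pay $2(|\gamma|-1)$ instead of $|\gamma|$.
\end{proof}

It therefore suffices to study executions. We first record what happens to runs.

\begin{lemma}\label{runs}
The interval occupied by a run of $w_r$ contains at most $2\log n+4$ sharp cuts at any time
$r'\ge r$.
\end{lemma}

\begin{proof}
Let the run consist of symbols $y_0$, and let $y_{i+1}$ be the nonterminal for $y_iy_i$ if there is
one. The symbols that overlap the interval always form a word $\beta\,y_i^c\,\beta'$ with $c\ge0$
and $|\beta|,|\beta'|\le i+1$. Indeed, a round for $y_iy_i$ increases $i$ and adds at most one
symbol on each side. Any other round removes no cut inside $y_i^c$, and it can lengthen $\beta$ or
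$\beta'$ only from zero to one. Finally, $2^i\le n$.
\end{proof}

\section{Main result}

The following two theorems hold for both variants of \RP{} and for every way of breaking ties.

\begin{theorem}\label{lower}
$\alpha_{\mathsf{RePair}}(2,n)\ge 2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

\begin{theorem}\label{upper}
$\alpha_{\mathsf{RePair}}(n)\le 2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

\subsection{The lower bound}

A \emph{schedule} for a word $z$ consists of $d$ \emph{stages}. Each stage is a list of at most
$\mu$ different digrams $AB$ with $A\ne B$. The schedule is applied by replacing the listed digrams
by new nonterminals, one after the other. We require that every digram of a stage occurs in the
word at the beginning of that stage, and that no symbol belongs to more than four digrams of one
stage.

\begin{lemma}\label{force}
Let a schedule transform $z$ into $z^*$. There is a word $z'$ with $8d+1$ additional letters such
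that $|z'|\le(2\mu|z|)^{O(d)}$, $g(z')\le g(z)+O(d\mu\log|z'|)$, and every execution on $z'$ passes
through a word with prefix $z^*$, up to the names of nonterminals.
\end{lemma}

\begin{proof}
Take new letters $\$$ and $\#_{i,k}$ for $1\le i\le d$ and $1\le k\le 8$. We put
$z'=z\,\$\,H_1\cdots H_d$ and define $H_d,\dots,H_1$ in this order. Let $A_jB_j$ be the $j$-th
digram of stage $i$ and let $v_j$ be its value. Put $E_i=1+|z\,\$\,H_{i+1}\cdots H_d|$,
$N_j=(2\mu-j)E_i$ and
\[ H_i=\#_{i,1}\prod_j\bigl(v_j\#_{i,2}\,v_j\#_{i,3}\cdots v_j\#_{i,8}\,v_j\#_{i,1}\bigr)^{N_j}. \]
Since $|H_i|=O(\mu^2|z|E_i)$, the length bound holds. The rules of the schedule produce the words
$v_j$, and each power costs $O(\log|z'|)$. This gives the bound on $g(z')$.

During stage $i$, call a digram \emph{idle} if its value contains a letter $\#_{i',k}$ with $i'<i$.
We show that the rounds with non-idle digrams follow the schedule. Suppose they have done so up to,
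but excluding, the digram $A_jB_j$ of stage $i$. The digram between two consecutive parts among
$z,\$,H_1,\dots,H_d$ always has count one. So idle rounds have changed only $H_1,\dots,H_{i-1}$, and
these parts contain only idle digrams. By (F1), each copy of $v_{j'}$ in $H_i$ has become
$A_{j'}B_{j'}$ if $j'\ge j$, and a single symbol if $j'<j$. The parts $z,H_{i+1},\dots,H_d$
contribute less than $E_i$ to any count. Hence
\begin{itemize}
\item $A_jB_j$ has count at least $8N_j\ge8\mu E_i$,
\item $A_{j'}B_{j'}$ with $j'>j$ has count less than $8N_{j'}+E_i\le8N_j$,
\item a non-idle digram containing some $\#_{i,k}$ has count less than $4\cdot2\mu E_i$, and
\item every other non-idle digram has count less than $E_i$.
\end{itemize}
So the next non-idle round replaces $A_jB_j$.
\end{proof}

\begin{lemma}\label{binary}
There is a constant $C$ with the following property. For every word $z$ over $\sigma$ letters and
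every $n\ge2^{C\sigma}|z|$ there is $y\in\{a,b\}^n$ such that $g(y)\le g(z)+O(\sigma\log n)$ and
every execution on $y$ is at least as large as some execution on $z$.
\end{lemma}

\begin{proof}
Let the letters be $c_1,\dots,c_\sigma$, let $\varphi(c_i)=a^{2^i}b$ and $N=|z|+2$. Put
\[ y=\varphi(z)\,a^M\,b\prod_{i=1}^{\sigma}
   \bigl(a^{2^{\sigma+i}+2^i}\,b\,a^{2^{2\sigma+i}+2^i}\,b\bigr)^N, \]
where $M$ is chosen so that $|y|=n$. The bound on $g(y)$ is clear. For large $C$ the run $a^M$ is so
long that the first $3\sigma+1$ rounds create $X_{j+1}\to X_jX_j$ for $0\le j\le3\sigma$, where
$X_0=a$. Now $\varphi(c_i)$ has become $X_ib$, and the $i$-th factor of the product has become
$(X_{\sigma+i}X_ib\,X_{2\sigma+i}X_ib)^N$. The run $a^M$ has become a run of $Y=X_{3\sigma+1}$,
followed by some $X_j$ with strictly decreasing indices.

Ignore the rounds inside the run of $Y$. Until it is replaced, each digram $X_ib$ with
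$1\le i\le\sigma$ has count at least $2N$, while all other digrams have count at most $N+1$. So
these $\sigma$ digrams are replaced next, and we name their nonterminals $c_i$. The current word is
then $zz''$, where $z''$ has no two adjacent symbols $c_i,c_j$. The cut after $z$ is never removed,
because it is the only place where a symbol $c_i$ is followed by $Y$. Hence the digrams of the left
part never occur in the right part, and the rounds that affect the left part form an execution
on~$z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $h$ be large and $m=h2^h$. For $c\in\{0,1\}^h$, let $V_0(c)$ be the word $x_1x_2\cdots x_m$ of
different letters, except that $x_{i2^h}$ is replaced by a new letter $\bar x_{i2^h}$ whenever
$c_i=1$. We call the letters at the positions $i2^h$ \emph{variable}. With new letters
$\alpha_i,\beta_i,\delta_i$ define
\[ V_{i+1}(c)=\alpha_i\,V_i(c)\,\beta_i\,V_i(c)\,\delta_i\quad(0\le i<h),
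   \qquad v=\prod_{c\in\{0,1\}^h}V_h(c). \]

We encode $v$ over eight letters. Let $\Gamma_i$ be an alphabet of size $2^{i+3}$, split into two
halves. Choose an injective code $\psi_i:\Gamma_{i+1}\to\Gamma_i^2$ such that every codeword has its
first letter in the first half and its second letter in the second half, and every letter of
$\Gamma_i$ is used in four codewords. Let $k=O(h)$ be minimal with $|\Gamma_k|\ge m+4h$. Regard $v$
as a word over $\Gamma_k$ and put $z=\psi_0(\cdots\psi_{k-1}(v)\cdots)$. Then $|z|=2^{O(h)}$.

\claim{1} $g(z)=O(m)$.

\medskip\noindent
The segments between the variable letters cost $O(m)$ in total. Each of the $2^h$ words $V_h(c)$
then costs $O(h)$, and the codes cost $O(m)$.

\claim{2} There is a schedule for $z$ with $d=O(h)$ and $\mu=O(m)$ whose result has at least
$2^h(m-h)$ different factors of length $3h$.

\medskip\noindent
The first $k$ stages list the occurring codewords of $\psi_0,\dots,\psi_{k-1}$ and restore $v$.
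Then follow $h$ stages, numbered $i=0,\dots,h-1$. We maintain this invariant: before stage $i$,
every copy of $V_i(c)$ has become a word $y_1\cdots y_{m_i}$ of even length $m_i=m+2i$. Here
$y_j\in Y_j$ for pairwise disjoint sets $Y_j$ that do not depend on $c$, and $y_j$ covers at most
$2^i$ letters of $v$, at positions of $V_i(c)$ that do not depend on $c$.

Stage $i$ lists the occurring digrams from
\[ \alpha_iY_1,\quad Y_1Y_2,\quad Y_2Y_3,\quad\dots,\quad Y_{m_i-1}Y_{m_i},\quad Y_{m_i}\beta_i \]
in this order. It turns every copy of $V_{i+1}(c)$ into
\[ (\alpha_iy_1)(y_2y_3)\cdots(y_{m_i}\beta_i)\;(y_1y_2)(y_3y_4)\cdots(y_{m_i-1}y_{m_i})\;\delta_i, \]
where brackets denote new nonterminals. This preserves the invariant. Each listed digram covers at
most $2^h$ letters of $v$, and hence at most one variable letter. So each of the $m_i+1$ groups has
at most two digrams, and we have a valid schedule.

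In the end $V_h(c)$ consists of $m+2h$ symbols. Together they cover $2^hm$ letters from copies of
$V_0(c)$, and each covers at most $2^h$ letters. Thus any $3h$ consecutive symbols cover at least
$2^hm-(m-h)2^h=m$ of these letters, and so they determine $c$. They also determine their position,
since the sets $Y_j$ are disjoint. This proves Claim~2.

\medskip
Lemma~\ref{force} now yields a word $z'$ of length $2^{O(h^2)}$ over $O(h)$ letters with
$g(z')=O(h^3m)$. Every execution on $z'$ passes through a word with the factors from Claim~2. The
later rules and the final word form an SLP for that word. By Lemma~\ref{mk}, the execution has size
at least $2^h(m-h)/(3h)\ge4^h/4$.

Given a large $n$, take $h=\lfloor\varepsilon\sqrt{\log n}\rfloor$ for a small constant
$\varepsilon>0$. Lemma~\ref{binary} turns $z'$ into a binary word $y$ of length $n$ with
$g(y)=O(h^42^h)$ on which every execution has size at least $4^h/4$. The ratio is
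$\Omega(2^h/h^4)$.
\end{proof}

\subsection{The upper bound}

Fix an execution on a word $w$ of large length $n$, and put
\[ g=g(w),\quad L=\lceil\log n\rceil,\quad \lambda=\lceil\sqrt{L\log L}\,\rceil,\quad
   \Lambda=2^\lambda,\quad s=\lceil L/\lambda\rceil. \]
For $F=2^L,2^{L-1},\dots,2$, \emph{phase} $F$ consists of the rounds with $F/2<f_r\le F$. The
\emph{old word} of a phase is the word at its beginning. All digrams have count at most $F$ in it.
Within a phase, lengths and distances are measured in symbols of the old word, which we call
\emph{old symbols}.

A nonterminal created in phase $F$ has at most $F$ occurrences, and each use in a rule of the phase
consumes more than $F/2$ of them. So it is used at most once. The rules of the phase therefore form
a forest of binary trees with old symbols at the leaves. The word at the leaves of such a tree is a
\emph{pattern}.

\begin{lemma}\label{patterns}
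The following holds in phase $F$.
\begin{itemize}
\item[(a)] Each pattern has more than $F/2$ occurrences in the old word that become single symbols.
All these occurrences, of all patterns, are disjoint.
\item[(b)] No pattern contains a run of length four, and every word of length four occurs at most
once in all patterns together.
\item[(c)] At most two rounds remove cuts that carry a given digram of the old word.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because the roots are not consumed during the phase. By (a), no digram has two
non-overlapping occurrences in the patterns. This excludes $x^4$. So a factor of length four
contains a digram $xy$ with $x\ne y$, which occurs only once, and (b) follows. For (c), the rounds
are the inner nodes of the forest, and these correspond bijectively to the pairs of adjacent leaves.
A digram occurs at most twice among these pairs.
\end{proof}

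Call a cut \emph{frozen} at the end of phase $F$ if its digram has count at most $F/\Lambda$. By
(F2) and Lemma~\ref{patterns}(a), the digram at such a cut occurs in no pattern of the next
$\lambda-1$ phases. In particular, the cut survives these phases.

The next lemma is the key step: a difference between two parsings cannot travel far without leaving
a frozen cut behind.

\begin{lemma}\label{loss}
There is an integer $K=O(\Lambda L)$ with the following property. Consider two occurrences of a word
$u$ in the old word of a phase, and an interval $J$ of positions of $u$. Suppose that, at the end of
the phase, $J$ contains no cut common to both occurrences and no frozen cut of either. Then $J$
contains at most $K$ sharp cuts of the two occurrences together.
\end{lemma}

\begin{proof}
By shrinking $J$ we may assume that each of its endpoints is, at the end of the phase, a cut in one
of the occurrences. At each time let $I$ be the interval spanned by the common cuts in $J$. It
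shrinks from $J$ to the empty set. By (F1), both occurrences have the same symbols in $I$.

An endpoint of $I$ is never removed in both occurrences in the same round. Otherwise both would have
the same symbol on its outer side, and by the choice of $J$ the far end of this symbol would be a
further common cut in $J$.

Suppose that a round removes an endpoint of $I$ in one occurrence. If its digram consists of two
different symbols, this endpoint moves inwards by one symbol. If its digram is $yy$, then the left
endpoint moves over the first maximal run of $I$, which the two occurrences pair with opposite
parities, whereas the right endpoint moves by one symbol. The only exception is the round in which
$I$ vanishes, and before that round $I$ is a point or a single run. By Lemma~\ref{runs} it suffices
to show that each endpoint moves $O(\Lambda)$ times. We treat the left endpoint. The argument for
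the right one is symmetric.

Let the left endpoint move from $a_{i-1}$ to $a_i$ in round $r_i$, for $1\le i\le k$. Let $i<k$.
Just before round $r_i$, the cut $a_i$ lies in the interior of $I$, so it carries the same digram
$A_iB_i$ in both occurrences.

Suppose that $A_i\ne B_i$. In one occurrence $a_i$ is removed in round $r_{i+1}$, which removes
$f_{r_{i+1}}$ cuts in total. In the other occurrence it is either removed in a later round of the
phase, or it survives and is not frozen. In both cases there are more than $F/\Lambda$ further cuts
that share its fate and its digram. By (F2), all these cuts carried $A_iB_i$ before round $r_i$.
These occurrences of $A_iB_i$ do not overlap, so
\[ f_{r_i}>f_{r_{i+1}}+F/\Lambda . \]
Hence there are fewer than $\Lambda/2$ such indices $i$.

Suppose that $A_i=B_i$. Then move $i$ passed over the single symbol $A_i$. Round $r_{i+1}$ creates a
symbol with two copies of $A_i$ among its descendants, so $A_i$ is an old symbol. If the index
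$i+1<k$ is of the same kind, then $A_{i+1}$ is the old symbol that follows $a_i$, so $A_{i+1}=A_i$.
Thus consecutive indices of this kind give cuts with the same old digram that are removed in
different rounds. By Lemma~\ref{patterns}(c), at most two such indices are consecutive. Altogether
$k=O(\Lambda)$.
\end{proof}

\begin{lemma}\label{sharp}
There is $\rho=\Lambda L^{O(s)}$ with the following property. If $t$ is the beginning or the end of
a phase and all digrams have count at most $f\ge1$ in $w_t$, then there are at most $fg\rho$ sharp
cuts at time $t$.
\end{lemma}

\begin{proof}
Let $S$ be the set of sharp cuts at time $t$. We consider only the phases before $t$. The plan is to
find many disjoint digram occurrences in $w_t$ that have short descriptions.

By Lemma~\ref{runs} there is $K'=O(KL)$, $K'\ge5$, such that an interval with at most $3K+3$ sharp
cuts at the end of some phase contains fewer than $K'$ elements of $S$.

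A \emph{match} of a phase is an inclusion-maximal occurrence, in the old word, of a factor of a
pattern that has length at least four. By Lemma~\ref{patterns}(b), two matches share at most three
symbols. Comparing a match with an occurrence of its pattern that becomes a single symbol, we obtain
from Lemma~\ref{loss}:
\begin{itemize}
\item[$(*)$] An interval in the interior of a match that contains $K'$ elements of $S$ contains a
cut that is frozen at the end of the phase.
\end{itemize}
For $0\le j<L$, the $j$-th \emph{left zone} of a match is the set of elements of $S$ in its interior
whose distance from its left end lies in $[2^j,2^{j+1})$. \emph{Right zones} are defined in the same
way from the right end.

\claim{1} The zones of size at least $2K'$, taken over all phases, have total size at most $4s|S|$.

\medskip\noindent
Call $b\in S$ \emph{deep} in a match if the interior of the match contains $b$ and $K'$ elements of
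$S$ to the left of $b$. This happens for at most one match per phase. If it happens, then by $(*)$
the interval spanned by the nearest $K'$ of these elements contains a frozen cut. During the next
$\lambda-1$ phases this cut lies in the interior of no match, so $b$ is not deep. Hence $b$ is deep
in at most $s$ matches, and in each of them it belongs to two zones. At least half of the elements
of a zone of size at least $2K'$ are deep. This proves Claim~1.

\medskip
By Claim~1 we can choose $W=2K'L^{6i}$ with $0\le i<8s$ such that the zones with size in $[W,WL^6)$
have total size at most $|S|/2$. Call these zones \emph{medium}, and call those of size at least
$WL^6$ \emph{large}. Let $S'$ be the set of elements of $S$ that lie in no medium zone, so
$|S'|\ge|S|/2$. The \emph{weight} of an interval is the number of elements of $S'$ in it. Put
$U=WL^4=\Lambda L^{O(s)}$. We may assume that $|S|>2U$.

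Take the SLP from Lemma~\ref{balanced}, and let $D=O(L)$ be its depth. Each node of its derivation
tree occupies an interval of positions of $w$.

\claim{2} There are at least $|S|/(8U)$ nodes with non-overlapping intervals such that each of these
intervals has weight $\Omega(WL^3)$ and contains neither the minimum nor the maximum of a large
zone.

\medskip\noindent
Use half-open intervals, so that weights add up. At most $D|S'|/U$ nodes have weight above $U$.
Hence there are at most $2D|S'|/U$ maximal nodes of weight at most $U$, and they partition $w$.
Those of weight below $U/(4D)$ have total weight at most $|S'|/2$. So at least
$|S'|/(2U)\ge|S|/(4U)$ of them have weight at least $U/(4D)$. By Claim~1 there are at most
$4s|S|/(WL^6)$ large zones. Their minima and maxima lie in the closed intervals of at most
$16s|S|/(UL^2)\le|S|/(8U)$ of these nodes, which we discard. This proves Claim~2. We call the
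remaining intervals \emph{blocks}.

\claim{3} In each block one can choose an occurrence of a digram of $w_t$ such that this digram is
determined by the label of the node and one of $L^{O(s)}$ advice strings.

\medskip\noindent
We describe a decoder that knows the whole execution, the label and the advice, but not the position
of the block. It maintains the current word between two cuts $p<q$, the \emph{anchors}. Initially
these are the ends of the block, and the word is the value of the label. In each phase the decoder
moves each anchor inwards, over weight $O(LW)$, to a cut that survives the phase. It then updates
the word by (F1). There are at most $L$ phases, so the weight between the anchors always remains
$\Omega(WL^3)$. At time $t$ the decoder outputs the first digram between the anchors.

Consider one phase, and let $u$ be the part of the old word between $p$ and $q$. We describe how $p$
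is moved. The treatment of $q$ is symmetric. Let $e$ be the end of the longest, possibly empty,
prefix of $u$ that is a factor of a pattern. We speak of the \emph{short case} if $[p,e]$ has weight
at most $LW+5$, and of the \emph{long case} otherwise. Put $p^*=e$ in the short case and $p^*=p+2$
in the long case.

\smallskip\noindent\emph{Finding a surviving cut.}
We show that one of $O(L)$ hints lets the decoder locate a cut $p'\le p^*$ that survives the phase,
together with the old symbols between $p'$ and $p$.

In the short case $e<q$, and one of $\max(p,e-3),\dots,e$ survives. Otherwise one new symbol would
cover $[\max(p,e-4),e+1]$. Then $[p,e+1]$ would be a factor of a pattern, either directly or by
Lemma~\ref{patterns}(b), contrary to the choice of $e$. The hint names the surviving cut.

In the long case $[p,e]$ has length at least four and lies in a match. More than $LW$ elements of
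$S'$ lie strictly between $p$ and $e$. They belong to at most $L$ left zones of the match, none of
which is medium. So one of these zones, say the $j$-th, is large. Its minimum $a$ is not in the
block, so $a<p$. Both $a$ and $p$ have distance in $[2^j,2^{j+1})$ from the left end of the match.
Hence $[p-2^j,p]$ lies in the match and contains $a$ in its interior.

The first four symbols of $u$ tell the decoder the tree of the pattern and its alignment with $u$.
Let $\nu$ be the lowest node of this tree that covers $[p-2^j,p]$, and let $c<p$ be the position
between its children. We claim that one of $c,\dots,c+3$ survives. Otherwise one new symbol covers
$[c-1,c+4]$. The interval $[c,c+4]$ lies in the match, so by Lemma~\ref{patterns}(b) this symbol is
a node of the same tree in the same alignment. It has $c$ in its interior, so it is $\nu$ or an
ancestor of $\nu$. Then the cut $a\in S$ is removed, a contradiction. The hint consists of $j$ and
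the choice among $c,\dots,c+3$. The old symbols between $p'$ and $p$ can be read from the pattern.

\smallskip\noindent\emph{Moving the anchor.}
From now on, cuts are cuts at the end of the phase. We use the first of the following rules that
applies.

(i) If the anchor was placed by rule (iii) in one of the preceding $\lambda-1$ phases, it stays. It
survives because it was frozen.

(ii) Suppose that we are in the short case, and that no cut after $e$, up to and including the
$(3K+3)$-th sharp one, is frozen. These cuts lie inside $u$, since they span weight less than $K'$.
Among all occurrences of $u$ in the old word with these two properties, the decoder takes the
leftmost as a reference. Let $b_1<\dots<b_{3K+3}$ be the first sharp cuts after $e$ in the
reference, and let $b'_1<\dots<b'_{3K+3}$ be those in the block. The decoder moves the anchor to
$b_{K+1}$.

We check that $b_{K+1}$ is a cut in the block. By Lemma~\ref{loss}, the two occurrences have a
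common cut $c_1$ with $e<c_1\le\min(b_{K+1},b'_{K+1})$. They also have a common cut $c_2$ in
whichever of $[b_{2K+3},b_{3K+3}]$ and $[b'_{2K+3},b'_{3K+3}]$ ends first. By (F1) they agree
between $c_1$ and $c_2$. At least $K+1$ sharp cuts lie strictly between $c_1$ and $c_2$ in one
occurrence, and hence in both. So $c_1\le b_{K+1}<c_2\le b'_{3K+3}$, and $b_{K+1}$ is a cut in the
block.

(iii) Otherwise there is a frozen cut to the right of $p^*$ within weight $K'$ of $p^*$. In the
short case this holds because (ii) does not apply, and in the long case it follows from $(*)$. The
advice gives the number of the phase, the cases at both anchors, and the hints for $p'$ and for its
counterpart $q'$ on the right. By (F1), the decoder computes the word between $p'$ and $q'$ at the
end of the phase. It looks up the counts of its digrams and moves the anchor to the first frozen cut
to the right of $p^*$. This cut lies strictly between $p'$ and $q'$, because the weight between the
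anchors is $\Omega(WL^3)$.

Each rule moves the anchor over weight $O(LW)$. Only rule (iii) needs advice. It has $O(L^3)$
possible advice values and, by rule (i), is used at most $s$ times for each anchor. This proves
Claim~3.

\medskip
The blocks do not overlap, so each digram is chosen for at most $f$ of them. There are $O(gL)$
labels. Hence $|S|/(8U)\le f\cdot O(gL)\cdot L^{O(s)}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
By Lemma~\ref{sharp}, the old word of phase $F$ has at most $Fg\rho$ sharp cuts. We first count the
rounds of this phase whose digram consists of two different symbols.

By Lemma~\ref{patterns}(b), a pattern of length $k$ that is not a run has at least $k/6$ pairs of
different adjacent symbols. By Lemma~\ref{patterns}(a), these patterns therefore have total length
at most $12g\rho$, and this bounds the number of their rounds. The other patterns have the form $xx$
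or $xxx$. A pattern $xxx$ arises from the round for $xx$ and one round that attaches a left-over
$x$. Each maximal run of $x$ leaves at most one $x$ over, so the old word has more than $F/2$
maximal runs of $x$. Hence there are $O(g\rho)$ patterns $xxx$. Summing over the phases, $O(g\rho L)$
rounds replace a digram of two different symbols.

The remaining rounds replace digrams $xx$, at most once for each symbol $x$. They form chains
$X_1\to xx$, $X_2\to X_1X_1,\dots$ of length at most $L$. Each chain starts at one of the at most
$g$ letters of $w$, or at a nonterminal created by a round counted above. So $T=O(g\rho L^2)$.

Finally, $w_T$ has no run of length four, and by Lemma~\ref{sharp} it has at most $g\rho$ sharp
cuts. So $|w_T|=O(g\rho)$. The execution thus has size $O(g\rho L^2)$, and
\[ \log(\rho L^2)=\lambda+O(s\log L)=O\bigl(\sqrt{\log n\log\log n}\bigr). \qedhere \]
\end{proof}

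The factor $\sqrt{\log\log n}$ arises because each of the $O(s)$ pieces of advice, and each of the
$O(s)$ scales tried for $W$, costs a power of $\log n$ rather than a constant. We leave open whether
the ratio is $2^{\Theta(\sqrt{\log n})}$.

\end{document}
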